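# Compactly Supported Orthonormal Wavelets in Anisotropic Settings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Daubechies' theorem on compactly supported orthonormal wavelets to three anisotropic settings. Every expansive integer matrix $A$ admits $|\det A|-1$ real, compactly supported orthonormal wavelets of any prescribed smoothness. Every doubling metric measure space has an orthonormal basis of boundedly supported wavelets of any prescribed Hölder exponent less than $1$. Every continuous ellipsoid cover $\Theta$ of $\mathbb R^n$ has such a basis with any prescribed smoothness and number of vanishing moments. As an application, we obtain unconditional bases and a square function characterization of the Hardy spaces $H^p(\Theta)$ for all $0<p\le1$.

*Mathematics Subject Classification.* 42C40, 42B30, 42B35.

*Key words and phrases.* orthonormal wavelet, expansive matrix, space of homogeneous type, continuous ellipsoid cover.

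## 1. Introduction

Daubechies [13] proved that, for every $s$, the space $L^2(\mathbb R)$ has an orthonormal wavelet basis generated by a compactly supported function of class $C^s$. Her construction rests on the Fejér–Riesz factorization, which fails in several variables and has no meaning without translations. This paper asks whether orthogonality, compact support and regularity can still be combined when the geometry is anisotropic. To our knowledge, the question has remained open in each of the following three settings.

The first is that of an expansive integer matrix $A$. Arbitrarily smooth compactly supported orthonormal wavelets are known for special matrices, through tensor products or constructions such as that of Belogay and Wang [4]. The difficulty already appears for the quincunx matrix $\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$, studied by Cohen and Daubechies [11]. A continuous example for it is due to Kovačević and Vetterli [23] and Villemoes [30]. For general $A$, Bownik [5], extending work of Strichartz [28], constructed smooth orthonormal wavelets without compact support. Han [18] obtained compactly supported tight frames and exponentially decaying orthonormal wavelets.

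The second is that of a space of homogeneous type. Auscher and Hytönen [3] constructed Hölder continuous orthonormal wavelets with exponential decay. In metric spaces, Hytönen and Tapiola [22] reached every exponent below $1$. Neither construction gives bounded support.

The third is that of a continuous ellipsoid cover $\Theta$, introduced by Dahmen, Dekel, and Petrushev [12], where the anisotropy changes with the point and the scale. Frames were constructed in [14]. The Hardy spaces $H^p(\Theta)$ are defined for all $0<p\le1$ in [15], but the wavelet characterizations on spaces of homogeneous type [19, 20] reach only $p$ near $1$.

We give a positive answer in all three settings in Theorems 5.2, 5.3 and 5.4. Theorem 5.5 characterizes $H^p(\Theta)$ by wavelet coefficients for every $0<p\le1$.

For ellipsoid covers we use the idea behind the singular integrals of Bownik, Li, and Li [7]. They measure derivatives in the affine coordinates of the local ellipsoid, in which the polynomials of a given degree remain the same space. Taylor's formula then gives a gain between scales that beats any fixed distortion of shape, once the degree is large. We apply this to a refinement operator in place of a kernel. In all three settings we make the refinement operator exactly isometric by means of local rotations.

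Without translations, we average weighted polynomial projections, as in the Calderón–Zygmund decomposition of [15, 7]. The energy lost in averaging is a sum of local squares, and we store it in auxiliary functions at a finer scale. Auxiliary functions were used to gain orthogonality on the line by Donovan, Geronimo, and Hardin [16]. The description of wavelets by local unitary operators appears in [17], and our exchange of vectors is modeled on [2].

For a matrix $A$ the rotations must also be periodic, and we obtain them from the Lie–Trotter formula. In one variable, this way of approximating by polynomial loops is in Pressley and Segal [27], and Lawton [24] applied it to filters with prescribed zeros.

Section 2 contains the background. Section 3 constructs the local isometries, and Section 4 constructs the filters for a matrix $A$. The main theorems are stated in Section 5 and proved in Section 6.

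We write $F\lesssim G$ if $F\le CG$ with $C$ independent of the points, scales and functions involved, and $F\sim G$ if also $G\lesssim F$. The open unit ball of $\mathbb R^n$ is $\mathbb B^n$, and $\mathbb T^n:=\mathbb R^n/\mathbb Z^n$. We put $e(t):=e^{2\pi it}$ and $\hat f(\xi):=\int f(x)e(-x\cdot\xi)\,dx$.

## 2. Spaces of Homogeneous Type and Ellipsoid Covers

Let $(X,d)$ be a metric space with a Borel measure $\mu$ such that
$$0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty\qquad\text{for all }x\in X,\ r>0.$$
This covers all spaces of homogeneous type. Indeed, by Macías and Segovia [25], every quasi-distance $\rho$ satisfies $\rho^\beta\sim d$ for some metric $d$ and some $\beta>0$.

Let $\mathcal P$ be a finite-dimensional space of continuous real functions on $X$ that contains the constants. Define
$$\operatorname{osc}(f,E):=\inf_{P\in\mathcal P}\sup_E|f-P|.$$

**Definition 2.1.** We call $\mathcal P$ *admissible of order* $\sigma>0$ if there are $C,\kappa\ge1$ such that the following hold.

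(i) For all $P\in\mathcal P$, $x\in X$ and $r>0$,
$$\sup_{B(x,2r)}|P|\le \frac{C}{\mu(B(x,r))}\int_{B(x,r)}|P|\,d\mu.\tag{2.1}$$

(ii) For every $r>0$ and every maximal $r$-separated set $\{y_i\}$, there are continuous $\eta_i\ge0$ with $\sum_i\eta_i=1$, $\eta_i=0$ off $B(y_i,\kappa r)$, $\eta_i\ge1/C$ on $B(y_i,r)$, and
$$\operatorname{osc}(\eta_iP,B(x,h))\le C(h/r)^\sigma\sup_{B(y_i,r)}|P|\qquad\text{for }P\in\mathcal P,\ x\in X,\ 0<h\le r.\tag{2.2}$$

The constants form an admissible space of order $1$, as a Lipschitz partition of unity shows.

Suppose that $K^{-1}\mathbf 1_{B(x,r)}\le w\le\mathbf 1_{B(x,Kr)}$, and let $\pi$ be the orthogonal projection onto $\mathcal P$ in $L^2(w\,d\mu)$. Iterating (2.1) gives
$$\sup_{B(x,Kr)}|\pi f|\le C_K\Big(\frac1{\mu(B(x,r))}\int|f|^2w\,d\mu\Big)^{1/2}\le C_K'\sup_{\{w>0\}}|f|.\tag{2.3}$$

**Definition 2.2** ([12]). A *continuous ellipsoid cover* $\Theta$ is a family $\theta_{x,t}=x+M_{x,t}(\mathbb B^n)$, $x\in\mathbb R^n$, $t\in\mathbb R$, with $a_12^{-t}\le|\theta_{x,t}|\le a_22^{-t}$ and
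$$\|M_{x,t}^{-1}M_{y,t+u}\|\le a_52^{-a_6u},\qquad\|M_{y,t+u}^{-1}M_{x,t}\|\le a_3^{-1}2^{a_4u}\tag{2.4}$$
whenever $u\ge0$ and $\theta_{x,t}\cap\theta_{y,t+u}\ne\emptyset$. Here $a_1,\dots,a_6$ are positive constants, and necessarily $a_6\le a_4$.

The function $\rho_\Theta(x,y):=\inf\{|\theta|:x,y\in\theta\in\Theta\}$ is a quasi-distance for which Lebesgue measure is doubling. Fix a metric $d\sim\rho_\Theta^\beta$. By [7, Lemma 2.5, Propositions 2.8 and 2.10], there is $c_0>0$ such that
$$\theta_{x,t+c_0}\subset B(x,2^{-\beta t})\subset\theta_{x,t-c_0},\qquad x+2M_{x,t}(\mathbb B^n)\subset\theta_{x,t-c_0},\tag{2.5}$$
$$\theta_{y,t+u}\subset\theta_{x,t-c_0}\qquad\text{if }u\ge0\text{ and }\theta_{x,t}\cap\theta_{y,t+u}\neq\emptyset.\tag{2.6}$$
If $d(x,y)\le K2^{-\beta t}$, then $y\in\theta_{x,t-c}$ for some $c=c(K)\ge0$. Comparing both ellipsoids with $\theta_{x,t-c}$ in (2.4), we obtain
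$$\|M_{x,t}^{-1}M_{y,t+u}\|\le C_K2^{-a_6u}\qquad\text{for }u\ge0.\tag{2.7}$$

**Lemma 2.3.** *For $L\in\mathbb N$, the polynomials of degree less than $L$ form an admissible space of order $a_6L/\beta$ on $(\mathbb R^n,d,dx)$.*

*Proof.* By (2.4) and (2.5), $B(x,r)$ contains an ellipsoid centered at $x$, a fixed dilate of which contains $B(x,2r)$. An affine change of variables reduces (2.1) to the equivalence of norms on $\mathcal P$.

For (ii), write $r=2^{-\beta(t+c_0)}$, so that $B(y_i,r)\subset\theta_{y_i,t}$. Fix $b\in C_c^\infty(2\mathbb B^n)$ with $0\le b\le1$ and $b=1$ on $\mathbb B^n$. Put
$$b_i(y):=b(M_{y_i,t}^{-1}(y-y_i)),\qquad\eta_i:=b_i\Big/\sum_jb_j.$$
By (2.5) and doubling, the supports have the required size and $1\le\sum_jb_j\le C$.

Use the coordinates $y=y_i+M_{y_i,t}\xi$. By (2.7) and (2.1), the derivatives of $\eta_iP$ of order $L$ are bounded by $C\sup_{B(y_i,r)}|P|$. Let $h=2^{-\beta u}r$ with $u\geq 0$. If $B(x,h)$ meets the support of $\eta_i$, then the ellipsoid $\theta_{x,t+u}\supset B(x,h)$ has diameter $\lesssim2^{-a_6u}$ in these coordinates, by (2.7). Taylor's formula gives (2.2). ∎

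For $0<p\le1$, the space $H^p(\Theta)$ consists of the tempered distributions whose grand maximal function with respect to $\Theta$ lies in $L^p$; see [15]. Let $N_p$ be the least integer greater than $(\max(1,a_4)n+1)/(a_6p)$. A *$(p,2,s)$-atom* is a function $a$ supported in some $\theta\in\Theta$, with $\|a\|_2\le|\theta|^{1/2-1/p}$ and vanishing moments of order at most $s$. We use only the following facts, from [7, Lemmas 3.6 and 4.7, Theorems 3.10 and 4.10].

**Theorem 2.4.** *Let $0<p\le1$ and $s\ge N_p$. The space $H^p(\Theta)$ is complete, embeds continuously in $\mathcal S'$, and contains $L^2\cap H^p(\Theta)$ as a dense subspace. Finite sums of $(p,2,s)$-atoms satisfy $\|\sum\lambda_ia_i\|_{H^p(\Theta)}^p\lesssim\sum|\lambda_i|^p$. Every $f\in L^2\cap H^p(\Theta)$ is an $L^2$-convergent sum $\sum\lambda_ia_i$ of such atoms with $\sum|\lambda_i|^p\lesssim\|f\|^p_{H^p(\Theta)}$.*

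## 3. Local Isometries

In this section $\mathcal P$ is admissible of order $\sigma$, and all functions are real. We first adapt the dyadic cubes of [9, 21]. Each cube will either be separated from the others or have room for many disjoint bumps.

**Lemma 3.1.** *Let $0<\lambda\le1/(1000\kappa)$ and $0<\delta\le\lambda/20$. There are Borel partitions $\mathcal D_k$ of $X$, $k\in\mathbb Z$, with $\mathcal D_{k+1}$ refining $\mathcal D_k$, and $\delta^k$-separated centers $x_Q$, $Q\in\mathcal D_k$, such that*
$$B(x_Q,\delta^k/8)\subset Q\subset B(x_Q,2\delta^k).$$
*Call $Q\in\mathcal D_k$ isolated if $\operatorname{dist}(Q,X\setminus Q)\ge8\kappa\lambda\delta^k$. If $Q$ is not isolated, then $B(x_Q,2\delta^k)$ contains at least $1/(400\kappa\lambda)$ points that are $10\kappa\lambda\delta^k$-separated.*

*Proof.* Let $X_k$ be a maximal $\delta^k$-separated set, and put $h:=10\kappa\lambda\delta^k$. Join two points of $X_{k+1}$ if their distance is at most $h$. Call a component of this graph small if its diameter is less than $\delta^k/8$.

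In each small component pick one point, and give all points of the component the same parent, namely a point of $X_k$ nearest to the one picked. Every other point of $X_{k+1}$ receives a nearest point of $X_k$ as its parent. A child is then within $\frac98\delta^k$ of its parent. A point of $X_{k+1}$ at distance less than $\delta^k/4$ from $y\in X_k$ has parent $y$.

For $y\in X_k$, let $F_{k,y}$ be the set of limits of sequences of descendants of $y$ whose generations tend to infinity. These closed sets cover $X$ and satisfy $F_{k,y}\subset B(y,2\delta^k)$. Each is the union of the finitely many sets belonging to the children of $y$.

Make the sets of generation $0$ disjoint by enumerating them. For $k>0$, divide each cube among its children in the same way. For $k<0$, take unions of children. This gives nested partitions into cubes $Q\subset F_{k,x_Q}$. If $F_{k,y'}$ meets $B(y,\delta^k/8)$, then $y'$ has a child at distance less than $\delta^k/4$ from $y$, so $y'=y$. This proves the inner inclusion.

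If $Q$ is not isolated, a child $x'$ of $x_Q$ is joined to a point with a different parent. Its component is therefore not small, and some path from $x'$ reaches distance $\delta^k/20$ from $x'$. Along this path, the distance to $x'$ takes a value in each interval $[2jh,(2j+1)h]$ with $0\le2jh\le\delta^k/20$. Choose one point for each such $j$. ∎

Let $E_k$ be the space of functions that agree with an element of $\mathcal P$ on each $Q\in\mathcal D_k$. Let $\Pi_k$ be the cube-by-cube orthogonal projection onto $E_k$. By (2.3), it is bounded in the supremum norm on each cube, independently of $\delta$. Put
$$\omega_k(f):=\sup_{x\in X}\operatorname{osc}(f,B(x,10\delta^k)).$$

**Lemma 3.2.** *There are $\lambda$ and $C_1$, independent of $\delta\le\lambda/20$ and of $k$, and linear maps $J_k:E_k\to E_{k+1}$ with the following properties.*

(i) *$J_kP=P$ for $P\in\mathcal P$, and $J_kf(x)$ depends only on the restriction of $f$ to $B(x,6\delta^k)$.*

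(ii) *$\|J_kf-f\|_\infty\le C_1\omega_k(f)$ and $\omega_{k+1}(J_kf)\le C_1\delta^\sigma\omega_k(f)$.*

(iii) *On $E_k\cap L^2$, the map $J_k$ agrees with a unitary operator $U_k$ of $E_{k+1}\cap L^2$ that enlarges supports by at most $22\delta^k$.*

*Proof.* Put $r:=\delta^k$ and $Q^*:=B(x_Q,3r)$ for $Q\in\mathcal D_k$. Each $Q^*$ meets at most $N_0$ of these balls, where $N_0$ depends only on the doubling constant. Let $d_0:=\dim\mathcal P$ and $N_1:=N_0d_0$. Fix $\lambda\le 1/(1000\kappa)$ so small that
$$1/(400\kappa\lambda)>2N_1+N_0(N_1+d_0).\tag{3.1}$$
Constants below may depend on $\lambda$ but not on $\delta$.

*Step 1: averaging.* Take $\{y_i\}$ and $\{\eta_i\}$ from Definition 2.1 at the scale $\lambda r$. Let $\pi_i$ be the orthogonal projection onto $\mathcal P$ in $L^2(\eta_i\,d\mu)$. For $f\in E_k$, define
$$Sf:=\sum_i\eta_i\pi_if,\qquad\widetilde Sf:=\Pi_{k+1}Sf,$$
$$\mathcal E_Q(f):=\sum_{y_i\in Q}\int\eta_i\big(|f-\pi_if|^2+|\pi_if-Sf|^2+|Sf-\widetilde Sf|^2\big)\,d\mu.$$
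We have the pointwise identity $\sum_i\eta_i|\pi_if|^2=|Sf|^2+\sum_i\eta_i|\pi_if-Sf|^2$. Together with the Pythagorean theorem for $\pi_i$ and for $\Pi_{k+1}$, it gives
$$\|f\|_2^2=\|\widetilde Sf\|_2^2+\sum_{Q\in\mathcal D_k}\mathcal E_Q(f)\qquad\text{for }f\in E_k\cap L^2.\tag{3.2}$$

The form $\mathcal E_Q(f)$ depends only on the values of $f$ within distance $4\kappa\lambda r$ of $Q$. It vanishes if $f$ agrees there with an element of $\mathcal P$. Hence $\mathcal E_Q=0$ for isolated $Q$, and in general $\mathcal E_Q$ has rank at most $N_1$. Write $\mathcal E_Q=\sum_{j=1}^{N_1}\ell_{Q,j}^2$ with linear functionals $\ell_{Q,j}$. They annihilate $\mathcal P$, and (2.3) gives
$$|\ell_{Q,j}(f)|\le\mathcal E_Q(f)^{1/2}\lesssim\mu(Q)^{1/2}\sup_{Q^*}|f|.\tag{3.3}$$

*Step 2: auxiliary functions.* Suppose that $Q$ is not isolated. For each of the points given by Lemma 3.1, choose $y_i$ within $\lambda r$ of it. The corresponding functions $\Pi_{k+1}\eta_i$ have disjoint supports in $Q^*$. Let $Z_Q$ be their span. Since $\int\Pi_{k+1}\eta_i\,d\mu=\int\eta_i\,d\mu\gtrsim\mu(Q)$, we have $\|\Pi_{k+1}\eta_i\|_2\gtrsim\mu(Q)^{1/2}$. Thus every unit vector of $Z_Q$ has the form
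$$\Pi_{k+1}\sum_ic_i\eta_i\qquad\text{with }|c_i|\lesssim\mu(Q)^{-1/2}.\tag{3.4}$$

Enumerate the non-isolated cubes. For each in turn, choose
$$w_{Q,1},\dots,w_{Q,N_1},\ z_{Q,1},\dots,z_{Q,d_0}\in Z_Q$$
so that all the vectors chosen are orthonormal and are orthogonal to $E_k$ and to $\widetilde S(E_k)$. Each choice is subject to at most $2N_1+N_0(N_1+d_0)$ linear conditions, so it is possible by (3.1). Define
$$J_kf:=\widetilde Sf+\sum_{Q\text{ not isolated}}\ \sum_{j=1}^{N_1}\ell_{Q,j}(f)\,w_{Q,j}.$$
Property (i) is immediate. By (3.2), $J_k$ is an isometry on $E_k\cap L^2$.

*Step 3: proof of* (ii). Fix $x$ and put $m:=\sup_{B(x,10r)}|f|$. By (2.3), (3.3) and (3.4), we have $J_kf=\Pi_{k+1}F$, where $F=\sum_i\eta_iP_i$ with $P_i\in\mathcal P$. Moreover, $|P_i|\lesssim m$ on $B(y_i,\kappa\lambda r)$ for the boundedly many $i$ such that $\eta_i\not\equiv0$ on $B(x,2r)$. Hence $|J_kf(x)|\lesssim m$.

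The cubes of $\mathcal D_{k+1}$ have diameter at most $4\delta r$, and $14\delta r\le\lambda r$. Therefore (2.2) gives
$$\operatorname{osc}(J_kf,B(x,10\delta r))\lesssim\operatorname{osc}(F,B(x,14\delta r))\lesssim\delta^\sigma m.$$
Apply both bounds to $f-P$ and take the infimum over $P\in\mathcal P$. This proves (ii).

*Step 4: proof of* (iii). Let $e_{Q,1},\dots,e_{Q,d_0}$ be an orthonormal basis of $\mathcal P\mathbf 1_Q$. The functions $\phi_{Q,j}:=J_ke_{Q,j}$ are orthonormal, and $\phi_{Q,j}$ vanishes off $B(x_Q,8r)$. Each $z_{Q,j}$ is orthogonal to all the $e$'s and all the $\phi$'s. With sums over the non-isolated cubes, put
$$R_1f:=f-\sum\langle f,e_{Q,j}-z_{Q,j}\rangle(e_{Q,j}-z_{Q,j}),\qquad R_2f:=f-\sum\langle f,z_{Q,j}-\phi_{Q,j}\rangle(z_{Q,j}-\phi_{Q,j}).$$
These are orthogonal reflections of $E_{k+1}\cap L^2$. They enlarge supports by at most $6r$ and $16r$, respectively. The operator $U_k:=R_2R_1$ sends $e_{Q,j}$ to $\phi_{Q,j}$ when $Q$ is not isolated.

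If $Q$ is isolated, each set $\{\eta_i>0\}$ lies in $Q$ or misses it. Then $Se_{Q,j}=\widetilde Se_{Q,j}=e_{Q,j}$, and all the forms $\mathcal E_{Q'}$ vanish at $e_{Q,j}$. So $\phi_{Q,j}=e_{Q,j}$, and both reflections fix this vector. Thus $U_k=J_k$ on $E_k\cap L^2$. ∎

## 4. Filters for an Expansive Integer Matrix

Let $A$ be an $n\times n$ integer matrix whose eigenvalues all have modulus greater than $1$. Put
$$q:=|\det A|\geq 2,\qquad D:=A^T,\qquad\Gamma:=D^{-1}\mathbb Z^n/\mathbb Z^n,\qquad\Gamma':=\Gamma\setminus\{0\}.$$
Choose a norm on $\mathbb R^n$ such that $|D\xi|\ge\Lambda|\xi|$ with $\Lambda>1$; see [6, Lemma 2.2]. Write $[\xi]:=\operatorname{dist}(\xi,\mathbb Z^n)$, and fix $r_0>0$ such that $[\xi]=|\xi|$ for $|\xi|\le r_0$. Note that $\operatorname{dist}(\eta,\Gamma)\le[D\eta]$.

A *filter* is a function $m$ on $\mathbb T^n$ with $\sum_{\gamma\in\Gamma}|m(\xi+\gamma)|^2=1$. Its transfer operator is
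$$T_mf(\xi):=\sum_{\eta\in\mathbb T^n:\,D\eta=\xi}|m(\eta)|^2f(\eta).$$
The use of $T_m$ to study regularity is classical; see [10]. For $L\in\mathbb N$, let $\mathcal B_L$ be the Banach space of Borel functions on $\mathbb T^n$ with $|f(\xi)|\le C[\xi]^{2L}$, normed by the least such $C$.

Suppose that $\Psi\ge0$, that $\Psi(D\xi)=w(\xi)\Psi(\xi)$ with $w$ periodic, and that $H:=\sum_{l\in\mathbb Z^n}\Psi(\cdot+l)$ is bounded. Grouping the lattice points modulo $D^k\mathbb Z^n$ gives
$$\sum_{D^k\eta=\xi}w(\eta)\cdots w(D^{k-1}\eta)H(\eta)f(\eta)=\sum_{l\in\mathbb Z^n}\Psi(\xi+l)f(D^{-k}(\xi+l)).\tag{4.1}$$

The next lemma follows the scheme of [28, 5]: take a high power of a filter, then orthogonalize.

**Lemma 4.1.** *For each $L$ there is an even filter $m\ge0$ of class $C^L$ with $m(0)=1$, $m\lesssim\operatorname{dist}(\cdot,\Gamma')^L$, and $\|T_m^k\|_{\mathcal B_L\to\mathcal B_L}\lesssim\Lambda^{-2Lk}$ for all $k\ge1$.*

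*Proof.* Put
$$b(\xi):=\prod_{\gamma\in\Gamma'}\sum_{j=1}^n\sin^2\pi(\xi_j-\gamma_j),\qquad a:=b\Big/\sum_{\gamma\in\Gamma}b(\cdot+\gamma).$$
The function $a$ is smooth and even, and $0\le a\le1$. It vanishes exactly on $\Gamma'$, and it equals $1$ only at $0$.

We claim that there are $\varepsilon,\vartheta\in(0,1)$ such that
$$a(\eta)[\eta]^\varepsilon\le\vartheta[D\eta]^\varepsilon\qquad\text{for all }\eta.\tag{4.2}$$
Near $0$ this holds with $\vartheta=\Lambda^{-\varepsilon}$. Near $\Gamma'$ we have $a(\eta)\lesssim[D\eta]^2$, so it holds with $\vartheta=1/2$ on a neighborhood independent of $\varepsilon$. Outside these neighborhoods, $a\le1-c$ and $[\eta]/[D\eta]\le C$. A small $\varepsilon$ therefore works.

Let $\Phi(\xi):=\prod_{j\ge1}a(D^{-j}\xi)$. This function is even and is positive off $\mathbb Z^n\setminus\{0\}$. By Leibniz' rule, it has bounded derivatives of all orders. For $|\xi|>r_0$, let $k$ be the least positive integer with $|D^{-k}\xi|\le r_0$. Then $[D^{-k}\xi]\ge r_0/\|D\|$ and $|\xi|\le r_0\|D\|^k$. Iterating (4.2), we obtain
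$$\Phi(\xi)\le\vartheta^k[\xi]^\varepsilon[D^{-k}\xi]^{-\varepsilon}\lesssim[\xi]^\varepsilon|\xi|^{-\varepsilon'}$$
for some $\varepsilon'>0$.

Consequently, for a large integer $N\ge L$, the function $G:=\sum_l\Phi(\cdot+l)^{2N}$ is positive and of class $C^L$, and
$$\sum_{l\in\mathbb Z^n}|\xi+l|^{2L}\Phi(\xi+l)^{2N}\lesssim[\xi]^{2L}.\tag{4.3}$$
Define $m(\xi):=a(\xi)^N(G(\xi)/G(D\xi))^{1/2}$. We apply (4.1) with $\Psi=\Phi^{2N}$. The case $k=1$, $f=1$ shows that $m$ is a filter. In general it gives
$$T_m^kf(\xi)=G(\xi)^{-1}\sum_l\Phi(\xi+l)^{2N}f(D^{-k}(\xi+l)).$$
The operator bound now follows from (4.3). The other assertions are clear. ∎

**Lemma 4.2.** *Let $m\ge0$ be an even filter of class $C^L$, and let $\varepsilon>0$. There are trigonometric polynomials $m_1,\dots,m_q$ with real coefficients such that:*

(i) *the matrix $(m_j(\xi+\gamma))_{\gamma\in\Gamma,\,1\le j\le q}$ is unitary for all $\xi$;*

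(ii) *$\|m_1-m\|_{C^L}<\varepsilon$, and all derivatives of $m_1-m$ of order at most $L$ vanish on $\Gamma$.*

*Proof.* Let $l_1=0,l_2,\dots,l_q$ represent $\mathbb Z^n/A\mathbb Z^n$. Every $g\in C^L(\mathbb T^n)$ can be written uniquely as
$$g(\xi)=q^{-1/2}\sum_{j=1}^q e(-l_j\cdot\xi)\,v_j(D\xi),\qquad v\in C^L(\mathbb T^n,\mathbb C^q).\tag{4.4}$$
We have $(g(\xi+\gamma))_\gamma=F(\xi)v(D\xi)$, where $F(\xi)$ is a unitary matrix independent of $g$. The Fourier coefficients of $g$ are real exactly when $v(-\xi)=\overline{v(\xi)}$.

Let $\mathfrak g$ be the real Banach space of $C^L$ maps $Y:\mathbb T^n\to\mathfrak{su}(q)$ with $Y(-\xi)=\overline{Y(\xi)}$.

*Step 1: a smooth completion.* For $0\le t\le1$, put $g_t:=(1-t)q^{-1/2}+tm$. Let $v_t$ correspond by (4.4) to the filter $g_t/(\sum_\gamma g_t(\cdot+\gamma)^2)^{1/2}$. Then $v_0$ is the first coordinate vector, $v_1$ corresponds to $m$, and $|v_t|=1$. These filters are real valued, so $v_t^*\dot v_t=0$. They are also even. Hence
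$$Y_t:=\dot v_tv_t^*-v_t\dot v_t^*\in\mathfrak g,\qquad Y_tv_t=\dot v_t.$$
Solve $\dot V_t=Y_tV_t$ with $V_0=I$ in the Banach algebra of $C^L$ matrix functions. Then $V:=V_1$ has first column $v_1$. Moreover, $V$ is a $C^L$ limit of finite products of exponentials of elements of $\mathfrak g$.

*Step 2: polynomial approximation.* Let $E_{ij}$ be the matrix units. Call $Y\in\mathfrak g$ elementary if
$$Y(\xi)=R\big(e(l\cdot\xi)E_{12}-e(-l\cdot\xi)E_{21}\big)R^T\qquad\text{with }l\in\mathbb Z^n,\ R\in O(q).$$
Then $Y^3=-Y$, so $\exp(tY)=I+(\sin t)Y+(1-\cos t)Y^2$ is a trigonometric polynomial with real coefficients.

Combining $l$ and $-l$, we see that the real span of the elementary maps contains
$$\cos(2\pi l\cdot\xi)\,R(E_{12}-E_{21})R^T\qquad\text{and}\qquad i\sin(2\pi l\cdot\xi)\,R(E_{12}+E_{21})R^T.$$
These constant matrices span the real antisymmetric matrices and the real symmetric traceless matrices, respectively. So the span contains all trigonometric polynomials in $\mathfrak g$, and it is dense by Fejér's theorem.

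The Lie–Trotter formula $\exp(Y+Y')=\lim_{k}(\exp(Y/k)\exp(Y'/k))^k$ holds in every Banach algebra. Therefore $V$ can be approximated in $C^L$ by finite products $\widetilde V$ of factors $\exp(tY)$ with $Y$ elementary.

*Step 3: matching the derivatives.* Let $\mathcal J$ denote the Taylor polynomial of degree $L$ at $0$. By density, there are elementary $Y^1,\dots,Y^K$ such that the $\mathcal JY^i$ form a basis of the finite-dimensional space $\mathcal J(\mathfrak g)$. Put $W_t:=\exp(t_1Y^1)\cdots\exp(t_KY^K)$ for small $t\in\mathbb R^K$. The smooth map $t\mapsto\mathcal J\log W_t\in\mathcal J(\mathfrak g)$ has invertible derivative at $0$.

If $\widetilde V$ is close to $V$, then $\log(\widetilde V^{-1}V)$ is a small element of $\mathfrak g$. By the inverse function theorem, $\mathcal J\log W_t=\mathcal J\log(\widetilde V^{-1}V)$ for some small $t$. Thus $\widetilde VW_t$ is a unitary trigonometric polynomial with real coefficients. It is close to $V$ in $C^L$ and has the same Taylor polynomial at $0$. Let $m_j$ correspond to its $j$-th column by (4.4). Then (i) and (ii) hold. ∎

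## 5. Compactly Supported Wavelets

We now iterate Lemma 3.2. The resulting wavelets are images of the discontinuous wavelets of Haar and Alpert [1].

**Proposition 5.1.** *Let $\mathcal P$ be admissible of order $\sigma$, and let $0<\tau<\sigma$. There are $\delta$, cubes as in Lemma 3.1, and real functions $\psi_{Q,j}$, boundedly many for each cube, such that for $Q\in\mathcal D_k$, $P\in\mathcal P$, $x\in X$ and $h>0$,*
$$\psi_{Q,j}=0\text{ off }B(x_Q,25\delta^k),\qquad\int\psi_{Q,j}P\,d\mu=0,\tag{5.1}$$
$$|\psi_{Q,j}|\lesssim\mu(Q)^{-1/2},\qquad\operatorname{osc}(\psi_{Q,j},B(x,h))\lesssim\mu(Q)^{-1/2}(h/\delta^k)^\tau.\tag{5.2}$$
*They form an orthonormal basis of $L^2(X)$ if $\mu(X)=\infty$, and of $L^2(X)\ominus\mathcal P$ otherwise.*

*Proof.* Fix $\delta\le\lambda/20$ with $C_1\delta^\sigma\le\delta^\tau$. From now on, constants may depend on $\delta$.

Let $f\in E_k$ have bounded support. Put $f_k:=f$ and $f_{i+1}:=J_if_i$. By Lemma 3.2,
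$$\omega_i(f_i)\le\delta^{\tau(i-k)}\omega_k(f),\qquad\|f_{i+1}-f_i\|_\infty\le C_1\delta^{\tau(i-k)}\omega_k(f).$$
So $f_i$ converges uniformly to a function $I_kf$, and
$$\|I_kf-f\|_\infty\lesssim\omega_k(f),\qquad\omega_i(I_kf)\lesssim\delta^{\tau(i-k)}\omega_k(f)\quad\text{for }i\ge k.\tag{5.3}$$
The value $I_kf(x)$ depends only on $f$ in $B(x,7\delta^k)$. It equals $P(x)$ if $f=P\in\mathcal P$ on that ball.

The supports of the $f_i$ stay in one ball, so $f_i\to I_kf$ in $L^2$. Hence $I_k$ extends to an isometry on $E_k\cap L^2$, and $I_k=I_{k+1}J_k$. The closed subspaces $V_k:=I_k(E_k\cap L^2)$ therefore increase with $k$.

For $Q\in\mathcal D_k$, let $\{h_{Q,j}\}_j$ be an orthonormal basis of the orthogonal complement of $\mathcal P\mathbf 1_Q$ in $E_{k+1}\mathbf 1_Q$. Define
$$\psi_{Q,j}:=I_{k+1}U_kh_{Q,j}.$$
By Lemma 3.2(iii), these functions form an orthonormal basis of $V_{k+1}\ominus V_k$ as $Q$ runs over $\mathcal D_k$.

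The function $U_kh_{Q,j}$ is a unit vector of $E_{k+1}$ that vanishes off $B(x_Q,24\delta^k)$. By (2.3) and doubling, it is bounded by $C\mu(Q)^{-1/2}$. This gives the support condition in (5.1), and (5.3) gives (5.2). Each $P\in\mathcal P$ agrees on $B(x_Q,25\delta^k)$ with an element of $V_k$, so the integral in (5.1) vanishes.

If $f$ is Lipschitz with bounded support, then $\|\Pi_kf-f\|_\infty+\omega_k(\Pi_kf)\le C_f\delta^k$. By (5.3), $I_k\Pi_kf\to f$ in $L^2$ as $k\to\infty$. Thus $\bigcup_kV_k$ is dense.

Locality, (5.3) and (2.3) show that every $g\in V_k$ satisfies $|g(x)|\lesssim\mu(B(x,\delta^k))^{-1/2}\|g\|_2$ almost everywhere. So $\bigcap_kV_k=\{0\}$ if $\mu(X)=\infty$. If $\mu(X)<\infty$, then $X$ is bounded by doubling, and $V_k=E_k=\mathcal P$ for all sufficiently negative $k$. ∎

We can now state the main results.

**Theorem 5.2.** *Let $A$ be an expansive $n\times n$ integer matrix, $q=|\det A|$, and $s\in\mathbb N$. There is a multiresolution analysis with a real, compactly supported, orthonormal scaling function of class $C^s$. It has real, compactly supported wavelets $\psi^1,\dots,\psi^{q-1}\in C^s(\mathbb R^n)$, with vanishing moments up to order $s$, such that*
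$$\{q^{k/2}\psi^j(A^kx-l):\ k\in\mathbb Z,\ l\in\mathbb Z^n,\ 1\le j<q\}$$
*is an orthonormal basis of $L^2(\mathbb R^n)$.*

**Theorem 5.3.** *Let $(X,d,\mu)$ be any doubling metric measure space, and let $0<\tau<1$. There are dyadic cubes and real functions $\psi_{Q,j}$, boundedly many for each cube, with the following properties. For $Q\in\mathcal D_k$, the function $\psi_{Q,j}$ has mean zero, vanishes off $B(x_Q,25\delta^k)$, and satisfies*
$$|\psi_{Q,j}(x)|\lesssim\mu(Q)^{-1/2},\qquad|\psi_{Q,j}(x)-\psi_{Q,j}(y)|\lesssim\mu(Q)^{-1/2}\big(d(x,y)/\delta^k\big)^\tau.$$
*These functions, together with $\mu(X)^{-1/2}$ when $\mu(X)<\infty$, form an orthonormal basis of $L^2(X)$.*

For a quasi-distance $\rho$ with $\rho^\beta\sim d$, this gives every Hölder exponent below $\beta$.

**Theorem 5.4.** *Let $\Theta$ be a continuous ellipsoid cover, and let $s\in\mathbb N$. There are dyadic cubes and an orthonormal basis $\{\psi_{Q,j}\}$ of $L^2(\mathbb R^n)$, with boundedly many $j$ for each $Q$, with the following properties. Each $Q$ lies in an ellipsoid $\theta_Q=x_Q+M_Q(\mathbb B^n)\in\Theta$ with $|\theta_Q|\sim|Q|$. The function $\psi_{Q,j}$ is of class $C^s$, vanishes off $\theta_Q$, and satisfies*
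$$\big|\partial^\alpha_\xi[\psi_{Q,j}(x_Q+M_Q\xi)]\big|\lesssim|Q|^{-1/2},\qquad\int\psi_{Q,j}(x)x^\alpha\,dx=0\qquad\text{for }|\alpha|\le s.\tag{5.4}$$

**Theorem 5.5.** *Let $0<p\le1$ and $s\ge N_p$. The wavelets of Theorem 5.4 form an unconditional basis of $H^p(\Theta)$. For $f\in L^2$, put*
$$\mathcal Wf:=\Big(\sum_{Q,j}|\langle f,\psi_{Q,j}\rangle|^2\,|Q|^{-1}\mathbf 1_Q\Big)^{1/2}.$$
*Then $f\in H^p(\Theta)$ if and only if $\mathcal Wf\in L^p$, and $\|f\|_{H^p(\Theta)}\sim\|\mathcal Wf\|_p$. The coefficient functionals and this equivalence extend by continuity to all of $H^p(\Theta)$.*

**Remark 5.6.** The proof of Theorem 5.2 gives no useful bound for the length of the filters. We make no claim about the endpoint $\tau=1$ in Theorem 5.3.

## 6. Proofs of Theorems 5.2–5.5

We use the following standard fact; see [31, Chapter 5] and [5]. Let $m_1,\dots,m_q$ be trigonometric polynomials satisfying Lemma 4.2(i), with $m_1(0)=1$. Then $\hat\varphi(\xi):=\prod_{k\ge1}m_1(D^{-k}\xi)$ defines a compactly supported $\varphi\in L^2$. If
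$$H:=\sum_{l\in\mathbb Z^n}|\hat\varphi(\cdot+l)|^2\equiv1,$$
then $\varphi$ is an orthonormal scaling function. In that case, the functions defined by $\widehat{\psi^{j}}(D\xi):=m_{j+1}(\xi)\hat\varphi(\xi)$, $1\le j<q$, generate an orthonormal wavelet basis.

*Proof of Theorem 5.2.* Choose $L>s$ with $\Lambda^L>\|D\|^{2(s+n)}$. Take $m$ from Lemma 4.1, and fix $k_0$ with $\|T_m^{k_0}\|<\Lambda^{-Lk_0}$ on $\mathcal B_L$. Take $m_1,\dots,m_q$ from Lemma 4.2, with $\varepsilon<1$ to be chosen.

By Taylor's formula, $|m_1-m|\lesssim\varepsilon\operatorname{dist}(\cdot,\Gamma)^L$. Hence $m_1(0)=1$ and
$$|m_1|\lesssim\operatorname{dist}(\cdot,\Gamma')^L,\qquad\big||m_1|^2-m^2\big|\lesssim\varepsilon\operatorname{dist}(\cdot,\Gamma')^{2L},\tag{6.1}$$
with constants independent of $\varepsilon$. Since $\operatorname{dist}(\eta,\Gamma')\,[\eta]\lesssim[D\eta]$, it follows that $\|T_{m_1}-T_m\|\lesssim\varepsilon$ on $\mathcal B_L$. For small $\varepsilon$, the operator $T:=T_{m_1}$ satisfies $\|T^{k_0}\|<\Lambda^{-Lk_0}$. Therefore
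$$\|T^k\|_{\mathcal B_L\to\mathcal B_L}\lesssim\Lambda^{-Lk}\qquad\text{for }k\ge1.\tag{6.2}$$

We next prove orthonormality. Any finite set of lattice points is distinct modulo $D^k\mathbb Z^n$ for large $k$. Since $|m_1|\le1$, each finite partial sum of $H$ is bounded by $T^k1=1$. So $H\le1$, and (4.1) gives $TH=H$.

By (6.1) and the filter identity, $1-|m_1(\xi)|^2\lesssim[\xi]^{2L}$. Hence
$$0\le1-H(\xi)\le1-|\hat\varphi(\xi)|^2\le\sum_{k\ge1}\big(1-|m_1(D^{-k}\xi)|^2\big)\lesssim|\xi|^{2L}.$$
By periodicity, $1-H\in\mathcal B_L$. Thus $1-H=T^k(1-H)\to0$ by (6.2), and $H\equiv1$.

For regularity, apply (4.1) with $\Psi=|\hat\varphi|^2$ and $f=[\,\cdot\,]^{2L}$, and integrate over $\mathbb T^n$. This gives
$$\int_{\mathbb R^n}|\hat\varphi(\xi)|^2[D^{-k}\xi]^{2L}\,d\xi=\int_{\mathbb T^n}T^kf\lesssim\Lambda^{-Lk}.$$
The sets $\{\xi:r_0/\|D\|\le|D^{-k}\xi|\le r_0\}$, $k\ge1$, cover $\{|\xi|>r_0\}$. On the $k$-th set, $|\xi|\le r_0\|D\|^k$. Therefore
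$$\int_{|\xi|>r_0}|\hat\varphi(\xi)|^2|\xi|^{2(s+n)}\,d\xi\lesssim\sum_{k\ge1}\|D\|^{2(s+n)k}\Lambda^{-Lk}<\infty,$$
and $\varphi\in C^s$ by the Sobolev embedding theorem.

The filters have real coefficients, so $\varphi$ is real. Each $\psi^j$ is a finite real combination of translates of $\varphi(A\,\cdot)$. Finally, $|m_{j+1}(\xi)|^2\le1-|m_1(\xi)|^2\lesssim|\xi|^{2L}$, so the moments of $\psi^j$ of order less than $L$ vanish. ∎

*Proof of Theorem 5.3.* Apply Proposition 5.1 with $\mathcal P$ the constants and $\sigma=1$. In this case (5.2) is the Hölder estimate. ∎

*Proof of Theorem 5.4.* Choose $L$ with $a_6L>a_4(s+1)$; in particular $L>s+1$. By Lemma 2.3, Proposition 5.1 applies to the polynomials of degree less than $L$, with $\tau:=a_4(s+\frac12)/\beta$. The vanishing moments follow from (5.1).

For $Q\in\mathcal D_k$, define $t_Q$ by $2^{-\beta(t_Q+c_0)}=25\delta^k$. Put $\theta_Q:=\theta_{x_Q,t_Q}$ and $M_Q:=M_{x_Q,t_Q}$. By (2.5), we have $B(x_Q,25\delta^k)\subset\theta_Q$ and $|\theta_Q|\sim|Q|$. The function
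$$g(\xi):=|Q|^{1/2}\psi_{Q,j}(x_Q+M_Q\xi)$$
is bounded and vanishes off $\mathbb B^n$.

Let $\xi\in\mathbb B^n$, $x=x_Q+M_Q\xi$, and $u\ge0$. By (2.5) and (5.2), the function $|Q|^{1/2}\psi_{Q,j}$ is within $C2^{-\beta\tau u}$ of an element of $\mathcal P$ on $\theta_{x,t_Q+u}$. By (2.4), in the coordinates of $\theta_Q$ this ellipsoid contains the Euclidean ball of radius $a_32^{-a_4u}$ about $\xi$. Differences of order $L$ annihilate $\mathcal P$, and $\beta\tau/a_4=s+\frac12$. Hence
$$\|\Delta_h^Lg\|_\infty\lesssim|h|^{s+1/2}\qquad\text{for }h\in\mathbb R^n.$$
For $0<\nu<L$, the quantity $\|g\|_\infty+\sup_h|h|^{-\nu}\|\Delta_h^Lg\|_\infty$ is an equivalent norm on the Hölder–Zygmund space of order $\nu$; see [29, Section 2.5.12]. So $g$ agrees almost everywhere with a function whose $C^s$ norm is bounded independently of $Q$ and $j$. This proves (5.4). ∎

*Proof of Theorem 5.5.* We follow the classical scheme of Meyer [26], with the Taylor estimate of [7, Lemma 5.10].

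Let $a$ be a $(p,2,s)$-atom supported in $\theta_{x,u}$. Only cubes with $\theta_Q\cap\theta_{x,u}\ne\emptyset$ contribute to $\mathcal Wa$. Those with $t_Q\ge u$ lie in $\theta_{x,u-c_0}$, by (2.6). By the inequalities of Hölder and Bessel, their contribution to $\|\mathcal Wa\|_p$ is at most
$$|\theta_{x,u-c_0}|^{1/p-1/2}\|a\|_2\lesssim1.$$

Each generation with $t_Q<u$ contains boundedly many contributing cubes. In the coordinates of $\theta_Q$, the ellipsoid $\theta_{x,u}$ has diameter $\lesssim2^{-a_6(u-t_Q)}$. Taylor's formula, (5.4) and the vanishing moments of $a$ give
$$|\langle a,\psi_{Q,j}\rangle|\lesssim2^{u(1/p-1)}|Q|^{-1/2}2^{-a_6s(u-t_Q)}.$$
These cubes contribute at most $C\sum2^{(u-t_Q)(1-p-a_6sp)}$ to $\|\mathcal Wa\|_p^p$. The sum is bounded because $s\ge N_p>(1/p-1)/a_6$. Hence $\|\mathcal Wa\|_p\lesssim1$. Theorem 2.4 now yields
$$\|\mathcal Wf\|_p\lesssim\|f\|_{H^p(\Theta)}\qquad\text{for }f\in L^2\cap H^p(\Theta).\tag{6.3}$$

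Conversely, let $f=\sum c_{Q,j}\psi_{Q,j}$ be a finite sum with nonzero coefficients, and put $\Omega_i:=\{\mathcal Wf>2^i\}$. Each cube in the sum belongs to exactly one of the families
$$\mathcal A_i:=\{Q:\ |Q\cap\Omega_i|>|Q|/2\ge|Q\cap\Omega_{i+1}|\},\qquad i\in\mathbb Z.$$
Among the cubes of the sum that lie in $\mathcal A_i$, let $R$ be maximal. Let $f_{i,R}$ be the part of the sum over the descendants of $R$ in $\mathcal A_i$, including $R$ itself. Then
$$\|f_{i,R}\|_2^2=\sum|c_{Q,j}|^2\le2\int_{R\setminus\Omega_{i+1}}(\mathcal Wf)^2\lesssim4^i|R|.$$
By (2.6), $f_{i,R}$ is supported in $\theta_{x_R,t_R-c_0}$, and it has vanishing moments up to order $s$. So it is $C2^i|R|^{1/p}$ times an atom. For fixed $i$ the cubes $R$ are disjoint, and $\sum_R|R|\le2|\Omega_i|$. By Theorem 2.4,
$$\|f\|_{H^p(\Theta)}^p\lesssim\sum_i2^{ip}|\Omega_i|\lesssim\|\mathcal Wf\|_p^p.\tag{6.4}$$

Now let $f\in L^2$ with $\mathcal Wf\in L^p$. By (6.4) and dominated convergence, the partial sums of its wavelet series are Cauchy in $H^p(\Theta)$, in any order. They converge to $f$ in $L^2$, and hence in $\mathcal S'$. So $f\in H^p(\Theta)$, and (6.4) holds for $f$.

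Together with (6.3) and Theorem 2.4, this shows that the finite wavelet sums are dense in $H^p(\Theta)$. The coefficient map therefore extends to an isomorphism of $H^p(\Theta)$ onto the space of sequences with
$$\Big(\sum_{Q,j}|c_{Q,j}|^2|Q|^{-1}\mathbf 1_Q\Big)^{1/2}\in L^p.$$
The unit vectors form an unconditional basis of this sequence space, which completes the proof. ∎
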